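# Borel extension for Shimura varieties and period images over every non-archimedean field of characteristic zero

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the rigid-analytic Borel extension and algebraicity theorems for all Shimura varieties of torsion-free level, and for all geometric period images, over every non-archimedean field of characteristic zero. The earlier theorems required a discretely valued $p$-adic field. Beyond abelian type they also required $p$ to be large, and for period images they required good reduction. Our proof uses no $p$-adic integral model of the target. Its main step is a theorem on $\mathbb B_{\rm dR}^+$-lattices over the punctured disc that needs no Galois action.

## 1. Introduction

A *non-archimedean field* is a field complete for a nontrivial non-archimedean absolute value. Let $\mathsf D$ be the closed unit disc with coordinate $z$, and let $\mathsf D^\times=\mathsf D\setminus\{0\}$. Throughout, $X$ is one of the following varieties over a number field $E\subset\mathbb C$.

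**(S)** A Shimura variety attached to an arbitrary Shimura datum $(G,\mathcal H)$, with torsion-free level. This means that the arithmetic groups uniformizing its components have torsion-free image in $G^{\rm ad}(\mathbb Q)$. We write $X^{\rm BB}$ for its Baily–Borel compactification.

**(G)** A geometric period image in the sense of [BOSY, §2.2]. This is the Stein factorization of the period map of a smooth projective family over a smooth $E$-variety, with neat monodromy. We write $X^{\rm BB}$ for the compactification of [BFMT]. It is the Proj of the ring of moderate-growth sections of powers of the Griffiths bundle, so it is defined over $E$.

**Theorem A.** *Let $K\supset E$ be any non-archimedean field, let $S$ be a smooth rigid space over $K$, and let $a\ge0$. Every analytic map $(\mathsf D^\times)^a\times S\to X_K^{\rm an}$ extends uniquely to an analytic map $\mathsf D^a\times S\to (X_K^{\rm BB})^{\rm an}$.*

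**Corollary B.** *For every reduced $K$-scheme $M$ of finite type, every analytic map $M^{\rm an}\to X_K^{\rm an}$ is algebraic. If $M$ is a connected algebraic group, every such map is constant.*

### Previous results

* Borel [Bo] proved the complex case for Shimura varieties. For complex period images see [BBT, BFMT].
* Oswal, Shankar and Zhu, with an appendix by Patel [OSZ], proved Theorem A for Shimura varieties of abelian type over discretely valued $p$-adic fields. Oswal and Pappas [OP] proved an analogue for local Shimura varieties.
* The strongest earlier result we know beyond abelian type is due to Bakker, Oswal, Shankar and Yao [BOSY, Theorem 1.1]. It treats discretely valued $p$-adic fields, for $p$ outside a finite set depending on $X$. It covers case (S). In case (G) it covers maps that meet the good reduction locus, and these extend into $X$ itself. The authors expect the good reduction hypothesis to be unnecessary.
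* Over fields such as $\mathbb C_p$, there are Picard theorems of Cherry and Ru [CR], and Sun [Su] proved algebraicity for moduli of curves. Sun asked whether algebraicity holds for the moduli space $\mathcal A_{g,N}$ of abelian varieties with level $N\geq 3$ [Su, Question 1.2]. Javanpeykar and Vezzani [JV, Theorem 1.8] proved Brody hyperbolicity of $\mathcal A_{g,N}$ in residue characteristic zero, and left mixed characteristic open.

### What is new

Theorem A removes the discreteness of the valuation, the restriction on $p$, and the good reduction hypothesis. Corollary B answers Sun's question and settles the case left open in [JV].

The restriction to characteristic zero is necessary. In characteristic $p$, Moret-Bailly's families give nonconstant maps $\mathbb P^1\to\mathcal A_{2,N}$, and one can compose these with a function that has an essential singularity.

In residue characteristic $p$, we deduce Theorem A from the following general result. Its terms are recalled in §2.

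**Theorem C.** *Let $F/\mathbb Q_p$ be finite. Let $\overline Y$ be a connected smooth projective $F$-variety, and let $Y$ be the complement of a simple normal crossings divisor. Suppose that $Y$ carries a de Rham $\mathbb Z_p$-local system with unipotent local monodromy whose Griffiths bundle on $\overline Y$ is big. Then there is a proper closed subset $\Sigma\subset Y$ with the following property. For every algebraically closed non-archimedean extension $C/F$, every analytic map $\mathsf D_C^\times\to Y_C^{\rm an}$ with image not contained in $\Sigma$ extends to $\mathsf D_C\to\overline Y_C^{\rm an}$.*

### Method

The $\mathbb Z_p$-lattice defines a norm on the Griffiths bundle, and algebraic sections are bounded for this norm (§4). The main point is that, after pullback to a punctured disc, the bundle has a generator whose norm is bounded above and below (§3). Bounded sections then extend across the puncture.

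Norms of this kind appear in [PST]. The logarithmic Riemann–Hilbert correspondence was first applied to this problem in [OSZ]. Step 2 of §3 is the decompletion method of Tate and Sen, as used in [Fa, LZ]. In residue characteristic zero we argue by specialization, as do [JV]. Like [BOSY], we reach several variables through a meromorphic extension, which we obtain by a version of Levi's classical argument.

## 2. Conventions and quoted results

We abbreviate "simple normal crossings" to snc. The letter $C$ denotes an algebraically closed non-archimedean field of characteristic zero. A bounded analytic function on $\mathsf D_C^\times$ extends to $\mathsf D_C$, as its Laurent series shows.

A map $f$ from $\mathsf D_C^\times$ to a quasi-projective variety is *meromorphic* if near $0$ it has the form $[g_0:\dots:g_N]$ with convergent power series $g_i$. Equivalently, its germ is a point of the variety over the field of meromorphic germs at $0$. This property is preserved by composition with algebraic morphisms. It holds if and only if $f$ extends to a map from $\mathsf D_C$ to one, or any, projective compactification.

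A *reparametrization* is a substitution $z\mapsto cz^d$ with $0<|c|\le1$ and $d\ge1$. A function $g$ is meromorphic at $0$ exactly when some $z^mg$ is bounded near $0$. Hence a map is meromorphic as soon as one of its reparametrizations is.

**Fact 1** ([Lü]; [Ha, Theorem 1.6]; [DLLZ2, §4.2]). Every finite étale cover of $\mathsf D_C^\times$ extends to a finite cover of $\mathsf D_C$ by a smooth curve. In particular, it splits after a reparametrization. If its ramification indices over $0$ divide $d$, its pullback by $z\mapsto z^d$ extends to a finite étale cover of $\mathsf D_C$. Restriction of finite étale covers from $\mathsf D_C$ to $\mathsf D_C^\times$ is fully faithful.

**Fact 2** ([LZ, Theorem 3.9]; [DLLZ, Theorems 1.1, 1.7 and 3.2.12]). Let $Y\subset\overline Y$ be an snc compactification of a connected smooth variety over a finite extension $F/\mathbb Q_p$. A $\mathbb Z_p$-local system $\mathbb L$ on $Y$ is de Rham if its stalk at one closed point is. In that case, extend $\mathbb L$ to the Kummer étale site, let $\mu:\overline Y_{\text{prokét}}\to\overline Y_{\rm an}$ be the projection, and put
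$$\overline V=\mu_*(\mathbb L\otimes\mathcal O\mathbb B_{\rm dR,log}),\qquad {\rm Fil}^i\overline V=\mu_*(\mathbb L\otimes{\rm Fil}^i\mathcal O\mathbb B_{\rm dR,log}).$$
Then $\overline V$ is a vector bundle filtered by subbundles, with an integrable logarithmic connection. It is the unique extension of its restriction to $Y^{\rm an}$ whose residues have eigenvalues in $\mathbb Q\cap[0,1)$. By GAGA it defines an algebraic filtered connection $D^{\rm alg}_{\rm dR}(\mathbb L)$ on $Y$.

For local systems with unipotent local monodromy, the residues are nilpotent, and $\overline V$ commutes with tensor operations and with pullback by maps of snc pairs. The *Griffiths bundle* is
$$\overline{\mathcal L}=\bigotimes_i\det{\rm Fil}^i\overline V,$$
where $i$ runs over the indices with $0\ne{\rm Fil}^i\overline V\ne\overline V$. If $r_i$ is the rank of ${\rm Fil}^i\overline V$, then $\overline{\mathcal L}$ is the deepest nonzero filtration step of $\bigotimes_i\bigwedge^{r_i}\overline V$.

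The local monodromy is unipotent whenever $\mathbb L/p^2$ is constant. This is Grothendieck's argument: the logarithm of a generator of inertia along a boundary component is conjugate to its multiples by infinitely many values of the cyclotomic character, so it is nilpotent.

**Fact 3.** In case (S), pass to a neat level. Then $X_{\mathbb C}$ carries a polarizable integral variation of Hodge structure $\mathbb V$, with neat monodromy and quasi-finite period map, which has the following property. Let $F$ be a $p$-adic completion of $E$, embedded in $\mathbb C$ over $E$. There are a $\mathbb Z_p$-local system $\mathbb L$ on $X_F$ and a surjection $g:P\to X_F$ from a smooth variety such that $g^*\mathbb L$ is de Rham and $D^{\rm alg}_{\rm dR}(g^*\mathbb L)_{\mathbb C}$ is the regular filtered connection underlying $g^*\mathbb V$.

In case (S), take $P=X_F$ and the representation ${\rm Lie}\,G^{\rm ad}$, and apply [LZ, Theorem 1.2] and [DLLZ, Theorem 5.3.1].

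In case (G), take for $P$ the smooth partial compactification of the base of the family that is proper over $X$. The variation and the étale local system extend to $P$ and descend to $X$ [BOSY, §2.2]. Over the original base, the comparison follows from [Sc1, Theorem 8.8] and the uniqueness in Fact 2. It extends to $P$ because both filtered connections are nonsingular there. Neither case restricts $p$.

**Fact 4.** Let $T$ be a smooth complex variety with an snc divisor $\Delta$.

(a) Every morphism $T\setminus\Delta\to X_{\mathbb C}$ extends to a morphism $\pi:T\to X^{\rm BB}_{\mathbb C}$ ([Bo, Theorem A]; [BFMT, Corollary 1.4]). The same then holds over $E$, since regularity of a rational map can be checked after a field extension.

(b) Suppose that $T$ is projective and that $\mathbb V$ is as in Fact 3. The pullback of $\mathbb V$ has unipotent local monodromy. A positive power of the Griffiths bundle of its Deligne extension is the pullback by $\pi$ of an ample line bundle ([BFMT, Corollary 1.4]; in case (S) see also [Mu, Proposition 3.4]). In particular, this Griffiths bundle is big if $\pi$ is generically finite onto its image.

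## 3. Lattices on the punctured disc

In this section $C$ has residue characteristic $p$. Choose compatible primitive roots of unity $\zeta_{p^k}$, and put
$$q=[(1,\zeta_p,\zeta_{p^2},\dots)]\in A_{\rm inf}=W(\mathcal O_{C^\flat}),\qquad \tau=q-1.$$
Then $\tau$ is a uniformizer of $B_{\rm dR}^+(C)$.

We use the v-site, with its sheaves $\widehat{\mathcal O}^+\subset\widehat{\mathcal O}$ and $\mathbb B=\mathbb B_{\rm dR}^+$. The sheaf $\mathbb B$ is $\tau$-adically complete and $\tau$-torsion-free, and $\mathbb B/\tau=\widehat{\mathcal O}$. On an affinoid perfectoid space, the higher cohomology of $\widehat{\mathcal O}$ vanishes, and that of $\widehat{\mathcal O}^+$ is killed by the maximal ideal $\mathfrak m_C$ [Sc2, Proposition 8.8].

**Definition 3.1.** A *Hodge datum* on a smooth rigid space over $C$ consists of:

1. a $\mathbb Z_p$-local system $\mathbb L$, for which we put $\mathbb M=\mathbb L\otimes\mathbb B$;
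2. a locally free $\mathbb B$-module $\mathbb N$ with $\mathbb M\subset\mathbb N\subset\tau^{-w}\mathbb M$ for some $w\geq0$;
3. an analytic vector bundle $V$ and an isomorphism $\mathbb N/\tau\mathbb N\cong V\otimes\widehat{\mathcal O}$;
4. a line subbundle $\mathcal L\subset V$ such that the natural map $h:\mathbb L\otimes\widehat{\mathcal O}=\mathbb M/\tau\mathbb M\to V\otimes\widehat{\mathcal O}$ has image $\mathcal L\otimes\widehat{\mathcal O}$.

For a $C$-point $y$, let $\|\cdot\|_y$ be the norm on the line $\mathcal L_y$ with unit ball $h(\mathbb L_y\otimes\mathcal O_C)$.

Hodge data and their norms pull back along arbitrary analytic maps over $C$.

**Theorem 3.2.** *Consider a Hodge datum on $\mathsf D^\times_C$. After a reparametrization, $\mathcal L$ has a generator $e$ such that $\|e\|_y$ and $\|e\|_y^{-1}$ are bounded on $\mathsf D^\times(C)$.*

We first prove a lemma on differential equations.

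**Lemma 3.3.** *Let $\mathcal E$ be a free $\mathcal O_{\mathsf D}$-module of rank $d$ with an operator $\nabla=z\frac d{dz}+A(z)$, where $N=A(0)$ is nilpotent. Every $\nabla$-stable subbundle $\mathcal K\subset\mathcal E|_{\mathsf D^\times}$ extends to a subbundle of $\mathcal E$.*

*Proof.* Write $A=\sum A_kz^k$. We solve $zG'+AG=GN$ with $G=\sum G_kz^k$ and $G_0=1$ by the recursion
$$(k+{\rm ad}\,N)G_k=-\sum_{j<k}A_{k-j}G_j .$$
Since $({\rm ad}\,N)^{2d}=0$, we have $\|(k+{\rm ad}\,N)^{-1}\|\le c|k|^{-2d}$. Hence $\|G_k\|\le c_1^k|k!|^{-2d}\le c_2^k$. So on a smaller disc, $\mathcal E=\mathcal O\otimes W$ and $\nabla=z\frac d{dz}+N$ for a $C$-vector space $W$.

We show by induction on $d$ that $\mathcal K=\mathcal O\otimes W'$ on this smaller punctured disc, for a subspace $W'\subset W$. Suppose $\mathcal K\neq0$. Choose a basis $w_1,\dots,w_d$ whose flag $W_j=\langle w_1,\dots,w_j\rangle$ satisfies $NW_j\subset W_{j-1}$. Let $j$ be minimal with $\mathcal K\cap(\mathcal O\otimes W_j)\ne0$. This intersection has rank one, so it has a unique meromorphic section $v$ with $w_j$-coordinate $1$.

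Then $\nabla v$ is a meromorphic section of $\mathcal K\cap(\mathcal O\otimes W_{j-1})=0$. As $\nabla$ raises the order of any pole away from $0$, the section $v$ has no such poles. Its Laurent expansion $\sum v_kz^k$ satisfies $(k+N)v_k=0$ for all $k$. Thus $v=v_0\in\ker N$. Now apply the induction hypothesis to $W/Cv_0$. ∎

### Proof of Theorem 3.2

Let $n$ be the rank of $\mathbb L$. By Fact 1, we may assume that $\mathbb L/p^4$ is constant, with basis $b_1,\dots,b_n$.

Put $R=C\langle z\rangle$ and $R_\infty=C\langle z^{1/p^\infty}\rangle$. Let $\widetilde{\mathsf D}$ be the perfectoid disc with ring $R_\infty$. A tilde also denotes the preimage in $\widetilde{\mathsf D}$ of an open subset of $\mathsf D$. Let $\gamma$ be the $C$-linear automorphism $z^{1/p^k}\mapsto\zeta_{p^k}z^{1/p^k}$, and write $\gamma z^\alpha=\zeta^\alpha z^\alpha$.

We have an orthogonal decomposition of $R$-modules $R_\infty=R\oplus R'$, where $R'$ is the closed span of the $z^\alpha$ with $\alpha\notin\mathbb Z$. For these $\alpha$ we have $|\zeta^\alpha-1|\ge|p|$. Therefore
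$$\gamma-1\text{ is invertible on }R',\qquad\|(\gamma-1)^{-1}\|\le|p|^{-1}.\tag{1}$$

Let $\mathsf T=\{|z|=1\}$, let $Z=[(z,z^{1/p},\dots)]$, and let $\xi$ generate the kernel of $A_{\rm inf}\to\mathcal O_C$. Define
$$\mathcal R=\varprojlim_m\,(A_{\rm inf}/\xi^m)\langle Z\rangle[1/p],\qquad \mathcal R_{\mathsf T}=\varprojlim_m\,(A_{\rm inf}/\xi^m)\langle Z^{\pm1}\rangle[1/p].$$
These rings are $\tau$-adically complete and $\tau$-torsion-free, with reductions $R$ and $\mathcal O(\mathsf T)$. They are therefore noetherian, and they embed in $\mathbb B(\widetilde{\mathsf D})$ and $\mathbb B(\widetilde{\mathsf T})$ respectively.

The automorphism $\gamma$ fixes $B_{\rm dR}^+(C)$ and sends $Z$ to $qZ$. Hence the $q$-derivative
$$\delta=(\gamma-1)/\tau$$
preserves both rings and induces $z\frac d{dz}$ modulo $\tau$. On a $\tau$-torsion-free module with a semilinear action of $\gamma$, it satisfies
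$$\delta(ux)=\delta(u)\gamma(x)+u\,\delta(x).\tag{2}$$

**Step 1. An integral basis over $\widetilde{\mathsf D}$.**

The monodromy group of $\mathbb L/p^m$ is a $p$-group. By Fact 1, $\mathbb L/p^m$ extends across the puncture after adjoining some $z^{1/p^k}$. By full faithfulness, the transition maps, the action of $\gamma$ and the sections $b_i$ extend too. So $\mathbb L|_{\widetilde{\mathsf D}^\times}$ extends to a $\gamma$-equivariant local system on $\widetilde{\mathsf D}$. We keep the notation $\mathbb L$ and $\mathbb M$ for the extensions.

Put $\mathcal G=\mathbb L\otimes\widehat{\mathcal O}^+$. Since $\mathcal G/p\cong(\widehat{\mathcal O}^+/p)^n$, the group $H^1(\widetilde{\mathsf D},\mathcal G/p)$ is killed by $\mathfrak m_C$. So a section of $\mathcal G/p^m$ lifts to $\mathcal G/p^{m+1}$ after multiplication by any $\varpi_m\in\mathfrak m_C$. Choose these elements with $|\varpi_4\cdots\varpi_m|\ge|p|$ for all $m$. It follows that $pb_i$ lifts from $\mathcal G/p^4$ to $\mathcal G=\varprojlim\mathcal G/p^m$.

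Dividing the lifts by $p$ gives sections $\epsilon_i\in\mathcal G(\widetilde{\mathsf D})$ with $\epsilon_i\equiv b_i \bmod p^3$. They form a basis of $\mathcal G$. The matrix $U\in{\rm GL}_n(R_\infty)$ of $\gamma$ in this basis satisfies $\|U-1\|\le|p|^3$.

**Step 2. Decompletion.**

Write $U=1+U_0+U_1$ with $U_0\in M_n(R)$ and $U_1\in M_n(R')$, and suppose $\|U_1\|\le|p|^k$ with $k\ge3$. Put $H=-(\gamma-1)^{-1}U_1$, so that $\|H\|\le|p|^{k-1}$. Changing the basis by $1+H$ replaces $U$ by
$$U+(1+H)^{-1}\bigl(-U_1+(U-1)\gamma(H)-H(U-1)\bigr).$$
This differs from $1+U_0$ by a matrix of norm at most $|p|^{k+2}$. The iteration converges. So we may choose the basis $(\epsilon_i)$ of $\mathcal G$ such that
$$U\in{\rm GL}_n(R),\qquad \|U-1\|\le|p|^3.\tag{3}$$

Since $H^1(\widetilde{\mathsf D},\widehat{\mathcal O})=0$, this basis lifts to a basis $(e_i)$ of $\mathbb M$. Let $\mathbf U$ be the matrix of $\gamma$ in the lifted basis. Suppose that $\mathbf U=\mathbf U'+\tau^mJ$ with $\mathbf U'\in M_n(\mathcal R)$ and $m\ge1$. After adjusting $\mathbf U'$, the reduction $\bar J$ of $J$ modulo $\tau$ lies in $M_n(R')$.

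Changing the basis by $1+\tau^mH$ replaces $\bar J$ by $\bar J+U\gamma(\bar H)-\bar HU$. On $M_n(R')$, the operator $\bar H\mapsto U\gamma(\bar H)-\bar HU$ differs from $\gamma-1$ by an operator of norm at most $|p|^3$. It is therefore bijective by (1), and we can make $\bar J=0$.

By induction and completeness, we may assume $\mathbf U\in{\rm GL}_n(\mathcal R)$. Thus
$$\mathcal M=\bigoplus_i\mathcal Re_i\subset\mathbb M(\widetilde{\mathsf D})$$
is stable under $\gamma$, and $e_i$ reduces to $\epsilon_i$.

**Step 3. A second lattice.**

The lattice $\mathbb N$ is given only away from the puncture. Define
$$\Lambda=\{x\in\mathcal M[1/\tau]\ :\ x|_{\widetilde{\mathsf D}^\times}\in\mathbb N(\widetilde{\mathsf D}^\times)\}.$$
This is a $\gamma$-stable $\mathcal R$-module. Since $R$ injects into $\mathcal O(\widetilde{\mathsf D}^\times)$, we have $\mathcal M\subset\Lambda\subset\tau^{-w}\mathcal M$. In particular, $\Lambda$ is finitely generated. Since $Z$ is invertible on $\widetilde{\mathsf D}^\times$,
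$$\Lambda\cap Z\mathcal M[1/\tau]=Z\Lambda.\tag{4}$$
By the definition of $\Lambda$, the map
$$\overline\Lambda:=\Lambda/\tau\Lambda\longrightarrow(V\otimes\widehat{\mathcal O})(\widetilde{\mathsf D}^\times)$$
is injective. So $\overline\Lambda$ is torsion-free, and hence finite free, over the principal ideal domain $R$.

We claim that $\overline\Lambda\subset V(\mathsf D^\times)$. Let $\chi\in R[T]$ be the characteristic polynomial of $U$, and lift it to $\widetilde\chi\in\mathcal R[T]$. The action of $\gamma$ on $\mathcal M/\tau\mathcal M$ is $R$-linear with matrix $U$. By Cayley–Hamilton, $\widetilde\chi(\gamma)\mathcal M\subset\tau\mathcal M$. Hence
$$\widetilde\chi(\gamma)^{w+1}\Lambda\subset\tau\mathcal M\subset\tau\Lambda,$$
so $\chi(\gamma)^{w+1}$ kills $\overline\Lambda$.

On a closed annulus $\mathsf A\subset\mathsf D^\times$ centred at $0$, we have
$$(V\otimes\widehat{\mathcal O})(\widetilde{\mathsf A})=\widehat{\bigoplus}_{\alpha\in\mathbb Z[1/p]\cap[0,1)}z^\alpha V(\mathsf A).\tag{5}$$
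On the summand indexed by $\alpha$, the operator $\chi(\gamma)$ is multiplication by $\det\bigl((\zeta^\alpha-1)-(U-1)\bigr)$. By (3), this is a unit of $R$ when $\alpha\ne0$. So elements of $\overline\Lambda$ have only a component with $\alpha=0$. This proves the claim.

In particular, $\gamma$ acts trivially on $\overline\Lambda$, which means that $\delta\Lambda\subset\Lambda$. By (2), $\delta$ induces an operator $\nabla$ on $\overline\Lambda$ satisfying
$$\nabla(ux)=zu'x+u\nabla x\qquad(u\in R).$$

**Step 4. The residue of $\nabla$ is nilpotent.**

The point $0\in\widetilde{\mathsf D}$ is fixed by $\gamma$. Restriction to it identifies $\mathcal M/Z\mathcal M$ with $\mathbb L_0\otimes_{\mathbb Z_p}B_{\rm dR}^+(C)$. Here $\gamma$ acts as $\sigma\otimes1$, for some $\sigma\in{\rm GL}(\mathbb L_0)$.

By Step 3, $(\gamma-1)^{w+1}\mathcal M\subset\tau^{w+1}\Lambda\subset\tau\mathcal M$. So $(\sigma-1)^{w+1}$ vanishes modulo $\tau$. Its entries lie in $\mathbb Z_p$, so it is zero. Thus $(\gamma-1)^{w+1}\mathcal M\subset Z\mathcal M$, and (4) gives $\delta^{w+1}\Lambda\subset Z\Lambda$. Hence $\nabla$ is nilpotent on $\overline\Lambda/z\overline\Lambda$.

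**Step 5. The kernel of the map to $V$ is horizontal.**

Let $\mathcal E=\overline\Lambda\otimes_R\mathcal O_{\mathsf D}$. Step 3 gives a map $\beta:\mathcal E|_{\mathsf D^\times}\to V$. Its kernel $\mathcal K$ is saturated, hence a subbundle. We show that $\mathcal K$ is $\nabla$-stable. The map $\mathcal K\to\mathcal E/\mathcal K$ induced by $\nabla$ is $\mathcal O$-linear. By the identity principle, it suffices to show that it vanishes on $\mathsf T$.

Lift a section $\kappa\in\mathcal K(\mathsf T)$ to $\mathcal R_{\mathsf T}\otimes_{\mathcal R}\Lambda$, and let $x$ be the image of this lift in $\mathbb N(\widetilde{\mathsf T})$. By (2), the submodule $\mathcal R_{\mathsf T}\Lambda\subset\mathbb N(\widetilde{\mathsf T})$ is $\delta$-stable, and $\delta x$ reduces to $\beta(\nabla\kappa)$ modulo $\tau\mathbb N$.

Since $\beta(\kappa)=0$, we have $x=\tau y$ with $y\in\mathbb N(\widetilde{\mathsf T})$. Then
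$$(\gamma-1)^2y=\tau\,\delta^2x\in\tau\mathbb N(\widetilde{\mathsf T}).$$
So $(\gamma-1)^2$ kills the reduction $\bar y\in(V\otimes\widehat{\mathcal O})(\widetilde{\mathsf T})$. By (5), $\gamma-1$ already kills $\bar y$. But $(\gamma-1)y=\delta x$. Hence $\beta(\nabla\kappa)=0$, as required.

**Step 6. Conclusion.**

By Steps 4 and 5 and Lemma 3.3, $\mathcal K$ extends to a subbundle of $\mathcal E$. The quotient is a vector bundle $\mathcal Q$ on $\mathsf D$, and $\beta$ induces an injection of sheaves $\mathcal Q|_{\mathsf D^\times}\to V$.

The elements $e_i\in\mathcal M\subset\Lambda$ define sections of $\mathcal Q$ on all of $\mathsf D$. Their images in $V$ are the sections $h(\epsilon_i)$, which therefore are analytic sections generating $\mathcal L$. So the $e_i$ span a submodule of $\mathcal Q(\mathsf D)$ of rank one. This submodule is free over $R$. Let $e$ be a generator, regarded on $\mathsf D^\times$ as a section of $\mathcal L$. Then
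$$h(\epsilon_i)=a_ie,$$
where $a_1,\dots,a_n\in R$ generate the unit ideal.

At a point of $\widetilde{\mathsf D}$ above $y\in\mathsf D^\times(C)$, the $\epsilon_i$ form an $\mathcal O_C$-basis of $\mathbb L_y\otimes\mathcal O_C$. Therefore
$$\|e\|_y\cdot\max_i|a_i(y)|=1 .$$
The function $\max_i|a_i|$ is bounded above and away from zero on $\mathsf D$. This proves the theorem. ∎

## 4. Proof of Theorem C

Let $\mathbb L$ be the given local system, and replace it by a suitable Tate twist of $\bigotimes_i\bigwedge^{r_i}\mathbb L$. By Fact 2, we may then assume that
$${\rm Fil}^1\overline V=0,\qquad{\rm Fil}^0\overline V=\overline{\mathcal L},\qquad{\rm Fil}^{-w}\overline V=\overline V,$$
where $\overline{\mathcal L}$ is the given big line bundle. Let $V$ and $\mathcal L$ be the restrictions to $Y^{\rm an}$.

**Lemma 4.1.** *The objects $\mathbb L$, $V$ and $\mathcal L$ are part of a Hodge datum on $Y_C^{\rm an}$. For every $k\ge 1$, every section in $H^0(\overline Y,\overline{\mathcal L}^{\otimes k})$ has bounded norm on $Y(C)$.*

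*Proof.* We first work on the pro-étale site of $Y^{\rm an}$. By [Sc1, Theorem 7.2], the sheaf $\mathbb N=(V\otimes\mathcal O\mathbb B_{\rm dR}^+)^{\nabla=0}$ is a locally free $\mathbb B^+_{\rm dR}$-module, and $\mathbb N\otimes\mathcal O\mathbb B_{\rm dR}^+=V\otimes\mathcal O\mathbb B_{\rm dR}^+$. Its reduction modulo ${\rm Fil}^1\mathbb B_{\rm dR}^+$ is therefore $V\otimes\widehat{\mathcal O}$.

Since $\mathbb L$ is de Rham, there is a filtered horizontal isomorphism $\mathbb L\otimes\mathcal O\mathbb B_{\rm dR}\cong V\otimes\mathcal O\mathbb B_{\rm dR}$. With our normalization, it gives
$$V\otimes{\rm Fil}^w\mathcal O\mathbb B_{\rm dR}\ \subset\ \mathbb L\otimes{\rm Fil}^0\mathcal O\mathbb B_{\rm dR}\ \subset\ V\otimes{\rm Fil}^0\mathcal O\mathbb B_{\rm dR}.\tag{6}$$
Take horizontal sections and apply the filtered Poincaré lemma [Sc1, Corollary 6.13]. We get
$${\rm Fil}^w\mathbb B_{\rm dR}^+\cdot\mathbb N\subset\mathbb L\otimes\mathbb B_{\rm dR}^+\subset\mathbb N,$$
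and hence a map $h:\mathbb L\otimes\widehat{\mathcal O}\to V\otimes\widehat{\mathcal O}$.

Put $\mathcal O\mathbb C={\rm gr}^0\mathcal O\mathbb B_{\rm dR}$. The second inclusion in (6) induces the map $h\otimes1:\mathbb L\otimes\mathcal O\mathbb C\to V\otimes\mathcal O\mathbb C$. Its image lies in $\mathcal L\otimes\mathcal O\mathbb C$, by the definition of the tensor product filtration. So $h$ takes values in $\mathcal L\otimes\widehat{\mathcal O}$.

Now cover $\overline Y^{\rm an}$ by finitely many affinoid étale toric charts $\Omega$, on each of which $\overline{\mathcal L}$ has a generator $s$. Let $\widetilde\Omega\to\Omega$ be a log affinoid perfectoid tower of finite Kummer étale covers that dominates the toric tower and trivializes $\mathbb L$. Choose a basis $(b_j)$ of $\mathbb L$ on $\widetilde\Omega$. By [DLLZ, §2.3], the sheaf ${\rm gr}^0\mathcal O\mathbb B_{\rm dR,log}$ is a polynomial algebra $\widehat{\mathcal O}[W_1,\dots,W_d]$ over $\widetilde\Omega$. Away from the boundary it equals $\mathcal O\mathbb C$.

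By the definition of ${\rm Fil}^0\overline V$, the generator $s$ is a section of $\mathbb L\otimes{\rm Fil}^0\mathcal O\mathbb B_{\rm dR,log}$. Its image in ${\rm gr}^0$ is $\sum_j b_j\otimes c_j(W)$, with $c_j\in\widehat{\mathcal O}(\widetilde\Omega)[W_1,\dots,W_d]$. Away from the boundary, $h\otimes1$ sends this element to $s\otimes1$. Comparing constant terms gives
$$s=\sum_jc_j(0)\,h(b_j).\tag{7}$$
So $h$ maps onto $\mathcal L\otimes\widehat{\mathcal O}$. Pulling back to the v-site of $Y_C^{\rm an}$ gives a Hodge datum.

The functions $c_j(0)$ are bounded, because they are defined on the whole affinoid $\widetilde\Omega$, including its boundary divisor. Every $C$-point of $\Omega$ lifts to $\widetilde\Omega$. So (7) bounds $\|s\|$. A global section of $\overline{\mathcal L}^{\otimes k}$ is a bounded function times $s^{\otimes k}$ on each of the finitely many charts, so it too has bounded norm. ∎

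Embed $\overline Y$ in $\mathbb P^N_F$. Since $\overline{\mathcal L}$ is big, every rational function on $\overline Y$ is a ratio of sections of a power of $\overline{\mathcal L}$. So there are sections $s_0,\dots,s_N$ of some $\overline{\mathcal L}^{\otimes k}$, not all zero, such that the embedding equals $[s_0:\dots:s_N]$ outside their common zero locus. Let $\Sigma$ be the intersection of that locus with $Y$.

Let $f:\mathsf D_C^\times\to Y_C^{\rm an}$ have image not contained in $\Sigma$. Apply Theorem 3.2 to the pullback of the Hodge datum. After a reparametrization, $f^*s_i=g_ie^{\otimes k}$, where $\|e\|$ is bounded away from zero. By Lemma 4.1 the functions $g_i$ are bounded, so they extend to $\mathsf D_C$. By the identity principle they are not all zero, and $f=[g_0:\dots:g_N]$. Thus $f$ is meromorphic. ∎

## 5. Maps from the punctured disc to $X$

**Proposition 5.1.** *For every $C\supset E$, every analytic map $f:\mathsf D_C^\times\to X_C^{\rm an}$ is meromorphic.*

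By Fact 1, a reparametrization of $f$ lifts to any given finite étale cover of $X$. So we may pass to such covers. In particular, we assume that the level is neat.

We also use the following construction. Suppose that $f$ maps to a quasi-projective variety $X'$ defined over a subfield $k_0\subset C$. Let $X_0\subset X'$ be the smallest closed $k_0$-subscheme through which $f$ factors. It is integral, by the identity principle. Choose a projective resolution $Y\to X_0$. This is the blow-up of a nonzero ideal. The pullback of that ideal to the smooth curve $\mathsf D_C^\times$ is nonzero, hence invertible. So $f$ lifts to a map to $Y$ that is Zariski dense over $k_0$. Choose an snc compactification $\overline Y$ of $Y$.

### Residue characteristic $p$

Let $F$ be the closure of $E$ in $C$, and take $\mathbb L$ and $P$ from Fact 3. Let $X'\to X_F$ be a finite étale cover trivializing $\mathbb L/p^2$. Construct $Y\to X'$ as above, with $k_0=F$.

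Since $P\to X_F$ is surjective, there is a dominant generically finite map $Y'\to Y$, with $Y'$ smooth and connected, such that $Y'\to X_F$ factors through $P$. Extend it to a map of snc compactifications $\overline{Y'}\to\overline Y$.

The local system $\mathbb L|_{Y'}$ is de Rham. So $\mathbb L|_Y$ has a de Rham stalk, and it is de Rham by Fact 2. Both have unipotent local monodromy. By Facts 2 and 3, the pullback to $\overline{Y'}_{\mathbb C}$ of the Griffiths bundle of $\mathbb L|_Y$ is the Griffiths bundle of the Deligne extension of $\mathbb V|_{Y'}$. That bundle is big by Fact 4(b).

Bigness descends along generically finite surjections and along field extensions. So Theorem C applies to $Y$. The lift of $f$ is Zariski dense, so it is meromorphic. Hence $f$ is meromorphic. ∎

### Residue characteristic zero

Now $\overline{\mathbb Q}\subset\mathcal O_C$. Let $k$ be the residue field of $C$. Construct $Y\to X$ as above, with $k_0=\overline{\mathbb Q}$, and extend it to $\pi:\overline Y\to X^{\rm BB}$.

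By Fact 4(b), there is a vector bundle $\mathcal W$ on $\overline Y_{\mathbb C}$ such that:

* $\mathcal W$ has an integrable logarithmic connection with nilpotent residues;
* $\mathcal W$ contains $\pi^*\mathcal A$ as a subbundle, for an ample line bundle $\mathcal A$ on $X^{\rm BB}$.

Indeed, take a tensor power of the Deligne extension of $\bigotimes_i\bigwedge^{r_i}\mathbb V$. By spreading out and specializing, data with these two properties exist over $\overline{\mathbb Q}$. We base change them to $\mathcal O_C$.

Fix an annulus $\mathsf A=\{|c|\le|z|\le1\}$ with $0<|c|<1$. By Raynaud's theory and semistable reduction [BL], the lift of $f|_{\mathsf A}$ extends to a map $\phi$ from a semistable formal model $\mathfrak A$ of $\mathsf A$ to the completion of $\overline Y_{\mathcal O_C}$. We may assume that $\mathfrak A$ dominates the standard model $zz'=c$. Its special fibre is a tree of smooth rational curves. Two of them are affine lines, corresponding to the boundary circles. The others are projective lines.

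Let $t$ be a local equation of a boundary component of $\overline Y$. Then $\phi^*t$ is invertible on the generic fibre. So near a smooth point of $\mathfrak A$, it is a constant times a unit. Near a node $xx'=b$, it is a constant times a unit times $x^m$, for some $m\in\mathbb Z$.

It follows that, on each component of the special fibre, $\phi^*\mathcal W$ inherits a connection with logarithmic poles only at the nodes. Each residue is an integral combination of commuting nilpotent residues of $\mathcal W$, so it is nilpotent. The residues on the two branches at a node are opposite, because $dx/x=-dx'/x'$.

A logarithmic connection on $\mathbb P^1_k$ with nilpotent residues and poles only in $\{0,\infty\}$ is isomorphic to $(\mathcal O^n,d+N\,du/u)$. Over $\mathbb C$ this is the uniqueness of Deligne's extension, and the general case follows by the Lefschetz principle. In particular, the underlying bundle is trivial, and if one of the two residues vanishes then so does the other.

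Apply this inductively, starting from the leaves of the tree. We find that the residues vanish at all nodes outside the chain joining the two affine components. So the connection has at most two poles on each projective component $\Gamma$, and $\phi^*\mathcal W|_\Gamma$ is trivial. Its subbundle $\phi^*\pi^*\mathcal A|_\Gamma$ then has degree at most zero. Since $\mathcal A$ is ample, $\pi\circ\phi$ contracts $\Gamma$.

The fibre of $\mathfrak A$ over the node of the standard model is connected and proper, so it is contracted too. Thus $f$ sends $\{|c|<|z|<1\}$ into the residue class of a single point of $X^{\rm BB}(k)$. Letting $c\to0$, the same holds for $\{0<|z|<1\}$. Suitable affine coordinates of $f$ are therefore bounded near $0$, and $f$ is meromorphic. ∎

## 6. Several variables

### Proof of Theorem A

Extensions are unique by the identity principle, so local extensions glue. We use induction on $a$, the case $a=0$ being trivial. We may assume that $S$ is affinoid.

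Write $z=z_1,z_2,\dots,z_a$ for the coordinates, and put $S'=\mathsf D^{a-1}\times S$. By induction, with $\mathsf D^\times\times S$ in place of $S$, the given map extends to
$$f:\mathsf D^\times\times S'\to(X_K^{\rm BB})^{\rm an}\subset(\mathbb P_K^N)^{\rm an}.$$
Let $x_0,\dots,x_N$ be the homogeneous coordinates.

**Step 1. Localization.**

Let $y$ be a Berkovich point of $S'$. Some coordinate, say $x_0$, does not vanish identically on the fibre of $\mathsf D^\times\times S'$ over $y$. The absolute values of its zeros on this fibre form a discrete subset of $(0,1]$. So there is $r\in|K^\times|^{\mathbb Q}$, with $r\le1$, such that $f^*x_0$ has no zero on the circle $|z|=r$ over $y$.

By compactness, $f^*x_0$ has no zero on $\{|z|=r\}\times\Omega$ for some connected strictly affinoid neighbourhood $\Omega$ of $y$. Finitely many such $\Omega$ cover $S'$. It therefore suffices to extend $f$ to $\{|z|\le r\}\times\Omega$. Let $B$ be the affinoid algebra of this space, and let $A=\mathcal O(\Omega)$. Both are regular domains.

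**Step 2. Meromorphic extension.**

On $\{|z|=r\}\times\Omega$, write
$$g_i=f^*(x_i/x_0)=\sum_{m\in\mathbb Z}a_{i,m}z^m,\qquad a_{i,m}\in A.$$
Choose a Berkovich point $\eta$ of $\Omega$ such that $A$ injects into the completed residue field $\mathcal H(\eta)$. For example, take a point above the Gauss point in a Noether normalization. Let $C$ be a completed algebraic closure of $\mathcal H(\eta)$.

The function $z_2\cdots z_a$ is nonzero at $\eta$. So the fibre $f_\eta$ maps $\mathsf D_C^\times$ into $X_C^{\rm an}$, and it is meromorphic by Proposition 5.1. Hence there is a nonzero polynomial $Q=\sum_{j=0}^dQ_jz^j\in C[z]$ such that no $Qg_{i,\eta}$ contains negative powers of $z$. That is,
$$\sum_{j=0}^dQ_j\,a_{i,m-j}=0\qquad\text{for all }i\text{ and all }m<0 .$$

This is a homogeneous linear system in finitely many unknowns, with coefficients in $A\subset C$. It therefore has a nonzero solution in $A$. For that solution, the functions $h_i=Qg_i$ lie in $B$, and $h_0=Q\ne0$. By the identity principle,
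$$h_i\,f^*x_j=h_j\,f^*x_i\quad\text{on }\{0<|z|\le r\}\times\Omega.$$

Consider a classical point where $z\ne0$ and $f^*x_j\ne0$. There $h_j$ generates the ideal $(h_0,\dots,h_N)$ in the analytic local ring. By faithful flatness, it does so in the local ring of $B$ as well. Since $B$ is Jacobson, $[h_0:\dots:h_N]$ defines a morphism of schemes ${\rm Spec}\,B[1/z]\to\mathbb P^N$ that induces $f$. Since $B$ is also reduced, it restricts to an $E$-morphism
$$\psi:{\rm Spec}\,B[1/z_1\cdots z_a]\to X.$$

**Step 3. Removal of indeterminacy.**

We check that $E[z_1,\dots,z_a]\to B$ is a regular homomorphism. Let $\mathfrak q\subset B$ be a prime lying over $\mathfrak p$. A regular system of parameters at $\mathfrak p$ has Jacobian matrix of full rank modulo $\mathfrak p$, because $E$ has characteristic zero. The derivations $\partial/\partial z_i$ extend to $B$. So these parameters remain linearly independent in $\mathfrak qB_{\mathfrak q}/\mathfrak q^2B_{\mathfrak q}$, and they are part of a regular system of parameters of $B_{\mathfrak q}$. Hence the homomorphism is flat with regular fibres. In characteristic zero, these fibres are geometrically regular.

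By Popescu's theorem [St, Tag 07GC], a regular homomorphism of noetherian rings is a filtered colimit of smooth ones. So $B=\varinjlim B_\lambda$, with each $B_\lambda$ smooth over $E[z_1,\dots,z_a]$. Since $X$ is of finite presentation, $\psi$ factors through a morphism
$${\rm Spec}\,B_\lambda[1/z_1\cdots z_a]\to X$$
for some $\lambda$.

The divisor $z_1\cdots z_a=0$ is snc in the smooth $E$-variety ${\rm Spec}\,B_\lambda$. By Fact 4(a), the morphism extends to ${\rm Spec}\,B_\lambda\to X^{\rm BB}$. The composite ${\rm Spec}\,B\to X^{\rm BB}$ induces the required analytic extension. ∎

### Proof of Corollary B

Let $f:M^{\rm an}\to X_K^{\rm an}$ be analytic. To prove that it is algebraic, we may assume that $M$ is affine.

Suppose first that $M$ is smooth, and choose an snc compactification $\overline M$. Locally on $\overline M^{\rm an}$, the boundary is given by $t_1\cdots t_a=0$. We apply Kiehl's tubular neighbourhood theorem [Ki, Theorem 1.18]. After refining the cover, the locus $|t_1|,\dots,|t_a|\le\varepsilon$ is, for small $\varepsilon$, the product of a smooth affinoid and a polydisc with coordinates $t_i$. Theorem A applies on this locus.

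The rest is covered by the loci $|t_i|\ge\varepsilon$, where the boundary has fewer branches. By induction on $a$, the map extends to $\overline M^{\rm an}\to(X_K^{\rm BB})^{\rm an}$. It is algebraic by GAGA.

In general, take a resolution $M'\to M$. The composite $(M')^{\rm an}\to X_K^{\rm an}$ is algebraic. The image of its graph in $M\times X_K$ is a closed reduced subscheme $\Gamma$, whose analytification is the graph of $f$. The projection $\Gamma\to M$ becomes an isomorphism after analytification, so it is an isomorphism. Thus $f$ is algebraic.

For the last assertion, the Lefschetz principle now reduces us to algebraic maps over $\mathbb C$. Every holomorphic map $\mathbb C\to X(\mathbb C)$ is constant, because horizontal holomorphic maps from $\mathbb C$ to a period domain are constant. A connected complex algebraic group is generated by its holomorphic one-parameter subgroups, so any morphism from it to $X_{\mathbb C}$ is constant. ∎
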